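\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\LG}{\mathfrak{g}}
\newcommand{\LT}{\mathfrak{t}}
\newcommand{\sO}{\mathsf{O}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\one}{\mathbf{1}}
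\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Cone}{\operatorname{Cone}}
\newcommand{\Shv}{\operatorname{Shv}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\hc}{\operatorname{hc}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\pr}{\mathrm{pr}}

\title{The Full Twist and the Spectral Decomposition of $G$-Categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $G$ be any complex reductive group. We show that every $G$-category with a generalized central character localizes over an explicit partial resolution of $T^*T^\vee/W$, which for $\mathrm{GL}_n$ is a Hilbert scheme of points, and that Gannon's nondegenerate quotient is one affine chart of this decomposition. The partial resolution is the projective spectrum of the ring of central maps into powers of the full twist. We compute this ring and prove that the full twist is ample.

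Along the way, we show for every Weyl group that the homology of a positive power of the full twist in Hochschild degree zero is even and is given by a symbolic power of the diagonal ideal. For symmetric groups, this is due to Elias--Hogancamp and Gorsky--Hogancamp.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Overview}
Let $G$ be a connected reductive group over $\CC$. A \emph{$G$-category} is a cocomplete DG category with an action of the convolution category $\D(G)$. In \cite{Gan}, Gannon extends Soergel's functor $\mathbb{V}$ to all $G$-categories. He shows that it factors through a \emph{nondegenerate quotient}, and that the Weyl group acts on the $N$-invariants of this quotient. In \cite{Gan2}, he describes nondegenerate $G$-categories in terms of coherent sheaves.

The nondegenerate quotient sees only a small part of a $G$-category. For example, it retains one simple object from each block of the BGG category $\mathcal{O}$. In this paper we give a geometric decomposition of the whole category. We attach to $G$ a variety $\X$ and show that a $G$-category with a generalized central character is the category of global sections of a sheaf of $G$-categories on $\X$ (Theorem \ref{Spectral}). The nondegenerate quotient is its value on one affine open subset (Theorem \ref{Chart}).

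\subsection{The Full Twist}
Fix opposite Borel subgroups $B = TN$ and $B^- = TN^-$, with Weyl group $W$ and root system $\Phi$, and set $d := \dim N$. Intertwining functors give an action of the braid group on the $N$-invariants of a $G$-category with a generalized central character. On the nondegenerate quotient this becomes the Gelfand-Graev action of $W$ \cite[Theorem 1.11]{Gan}. In particular, the \emph{full twist}, the square of the longest intertwining functor, becomes isomorphic to the identity there.

This suggests a way to find further quotients. Any central map between the identity and a shift of a power of the full twist can be inverted, and the full twist is periodic on the resulting quotient. We determine all maps from the identity to positive powers, and we prove that no nonzero object is killed by all of the corresponding quotients.

\subsection{The Spectral Variety}
Let $\sO := \CC[X_\bullet(T)]$ be the ring of functions on the dual torus $T^\vee$, whose points are the rank one local systems $L_\chi$ on $T$. Let $\sS := \Sym(\LT^*) = H^*(BT)$, with $\LT^*$ in cohomological degree two. Then $A := \sO \otimes \sS$ is the ring of functions on $T^*T^\vee = T^\vee \times \LT$. For $\alpha \in \Phi$ and $k \geq 0$, set
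\[
\qq_\alpha := (\alpha,\, 1 - e^{\alpha^\vee}), \qquad J_k := \bigcap_{\alpha \in \Phi} \qq_\alpha^k, \qquad R_k := \{f \in J_k : wf = \sgn(w)^k f \text{ for all } w \in W\}.
\]
The ring $R := \bigoplus_k R_k$ is finitely generated (Proposition \ref{FiniteGeneration}), and $\X := \Proj R$ is projective and birational over $T^*T^\vee/W$. The cohomological grading gives it an action of $\mathbb{G}_m$. For $G = \mathrm{GL}_n$, it is the Hilbert scheme of $n$ points on $\CC^\times \times \CC$ \cite{Hai}.

Fix a $W$-orbit $\oo \subset T^\vee$. We say that a $G$-category $\C$ has \emph{central character} $\oo$ if the action of $T$ on $\C^N$ is monodromic with generalized eigenvalues in $\oo$. A hat will denote completion along $\oo$, taken in each cohomological degree. We set $\hat\X := \Proj \hat R$ and let $\X_\oo \subseteq \hat\X$ be the fiber over $(\oo, 0)$. An element $f \in \hat R$ is \emph{homogeneous} if it lies in some $\hat R_k$ and has a single cohomological degree $|f|$. For $k > 0$ it defines a $\mathbb{G}_m$-stable affine open subset $\X_f \subseteq \hat\X$.

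\subsection{Statement of Main Results}
\subsubsection{The Ring of Central Maps}
Let $\Z$ denote the ind-completed derived category of character sheaves on $G$ with central character $\oo$. It is braided monoidal under convolution, and it acts by $G$-equivariant functors on every $G$-category with central character $\oo$. We denote its unit by $\one$.

\begin{Theorem}\label{Ring}
There is an invertible object $\Theta \in \Z$ which acts on $N$-invariants as the inverse full twist $\Av_*^N \Av_*^{N^-}[2d]$, and an isomorphism of bigraded rings
\[
\hat R \cong \bigoplus_{k \geq 0} \Hom^*(\Theta^k, \one).
\]
\end{Theorem}

\subsubsection{Spectral Decomposition}
A homogeneous $f \in \hat R_k$ thus gives a map $\Theta^k * c \to c[|f|]$ for every object $c$ of a $G$-category $\C$ with central character $\oo$. Let $\C[f^{-1}]$ be the localization of $\C$ in which these maps are inverted. Define the \emph{support} of $\C$ to be the complement in $\X_\oo$ of the union of those $\X_f$ for which $\C[f^{-1}] \simeq 0$. Our main result is the following.

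\begin{Theorem}\label{Spectral}
Let $f_1, \dots, f_r \in \bigoplus_{k > 0}\hat R_k$ be homogeneous elements such that the sets $\X_{f_i}$ cover $\X_\oo$. Then
\begin{equation}\label{Koszul}
\Cone(f_1) * \cdots * \Cone(f_r) \simeq 0.
\end{equation}
Moreover, the following hold for $G$-categories $\C$ with central character $\oo$.
\begin{enumerate}
\item The $G$-category $\C[f^{-1}]$ depends only on $\X_f$. Writing $f_I := \prod_{i \in I} f_i$, the functor
\[
\C \longrightarrow \lim_{\emptyset \neq I \subseteq \{1, \dots, r\}} \C[f_I^{-1}]
\]
is an equivalence of $G$-categories.
\item For $c, c' \in \C$, consider the $\hat R$-module $M(c, c') := \bigoplus_{k \geq 0} \Hom^*(c, \Theta^{-k} * c')$. If $c$ is compact, the cohomology of the associated sheaf on $\hat\X$ is the second page of a spectral sequence converging to $\Hom^*(c, c')$.
\item If $\Hom^*(c, \Theta^k * c')$ is finitely generated over $\hat A^W$ for every integer $k$, then $M(c, c')$ is finitely generated over $\hat R$.
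\item Every closed $\mathbb{G}_m$-stable subset of $\X_\oo$ is the support of some $\C$.
\end{enumerate}
\end{Theorem}

The nondegenerate quotient corresponds to the element $\eta := \prod_{\alpha \in \Phi}(1 - e^{\alpha^\vee})$ of $R_2$. We state this in the simply connected case, where the degenerate objects are described explicitly in \cite{Gan}.

\begin{Theorem}\label{Chart}
If $G$ is semisimple and simply connected and $\C$ has central character $\oo$, then $\C[\eta^{-1}]$ is the nondegenerate quotient of $\C$.
\end{Theorem}

\begin{Example}
Let $\oo = \{1\}$. If $G = \mathrm{SL}_2$, then $\X_\oo = \mathbb{P}^1$ is covered by $\X_\eta$ and $\X_\alpha$. The trivial $G$-category $\mathrm{Vect}$ is supported at the point outside $\X_\eta$. If $G = \mathrm{SL}_3$, then $\X_\oo$ is the punctual Hilbert scheme of three points. This is a surface, so uncountably many supports occur, although there are only three nilpotent orbits.
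\end{Example}

\subsubsection{Homology of the Full Twist}
Our methods also compute the Soergel bimodule homology of the full twist in all types. For a braid $\beta$, let $F_\beta$ be its Rouquier complex of bimodules over $\Sym(\LT)$, where a simple crossing is the complex $B_s \to \Sym(\LT)$ in degrees $0$ and $1$. Let $H(\beta)$ be the cohomology of $\Hom(\Sym(\LT), F_\beta)$, summed over internal degrees. This is the part of Khovanov--Rozansky homology in Hochschild degree zero. Let $\tau$ denote the full twist braid.

\begin{Theorem}\label{Parity}
Let $W$ be any Weyl group and take $\oo = \{1\}$. For $k \geq 0$, the homology $H(\tau^k)$ vanishes in odd homological degrees, and its completion is isomorphic to $\hat J_k / \LT^* \hat J_k$ as a homologically graded $\hat\sO$-module. For any braid $\beta$, the completions of the $H(\beta\tau^k)$ for $k \geq 0$ form a finitely generated $\hat R$-module, and so define a coherent sheaf on $\hat\X$.
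\end{Theorem}

\begin{Remark}
We compare these results with earlier work.
\begin{enumerate}
\item A spectral decomposition of $G$-categories over the space of central characters was constructed by Ben-Zvi--Gunningham \cite{BZG}. Theorem \ref{Spectral} refines it over each central character.
\item For symmetric groups, the parity in Theorem \ref{Parity} is due to Elias--Hogancamp and Hogancamp \cite{EH1, Hog}, and the description by ideals is due to Gorsky--Hogancamp \cite{GH}. These proofs use a recursion specific to type $A$ and the theorems of \cite{Hai}. The idea of building a projective variety from the full twist comes from \cite{GNR} and \cite{EH2}. Versions of the conjectures of \cite{GNR} for $\mathrm{GL}_n$ are proved in \cite{OR} and \cite{HL}.
\item Kivinen \cite{Kiv} identified $J_k$ with the equivariant homology of an affine Springer fiber, and $\X$ is studied in \cite{GKO}. Relations between affine Springer fibers, braid varieties and irregular connections are developed in \cite{Tri} and \cite{BBMY}. Section \ref{Stokes} follows this circle of ideas, and its paving is modeled on \cite{GKM}.
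\item The relation between character sheaves and the long intertwining functor appears in \cite{BFO}, \cite{CYD} and \cite{BT}, and Proposition \ref{Twist} is a form of it. Computations like Lemmas \ref{EndP} and \ref{Blocks} appear in \cite{Li} and \cite{HL}. Localization by cones of central maps is a standard technique \cite{Bal}.
\end{enumerate}
\end{Remark}

\begin{Remark}
We work at one central character at a time, and we do not prove that supports classify all ideals of $\D(G)$. Also, \eqref{Koszul} is a polynomial relation for the full twist of the kind conjectured in \cite{EH2}. That conjecture asks for maps into the first power of the full twist, whereas ours may involve higher powers, so it does not follow from Theorem \ref{Spectral}.
\end{Remark}

\subsection{Outline of Paper}
Section \ref{Prelim} constructs $\Z$ and $\Theta$. Section \ref{Stokes}, which is independent of it, identifies $J_k$ with the equivariant cohomology of a space of Stokes data. Section \ref{RingSection} combines these to prove Theorem \ref{Ring}. The remaining theorems are proved in Section \ref{SpectralSection}.

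\section{Categorical Preliminaries}\label{Prelim}
\subsection{Conventions}
If a group $H$ acts on a variety $Y$, then $\Shv(Y/H)$ is the ind-completion of the bounded constructible equivariant derived category with complex coefficients. Functors are extended to ind-objects by continuity. The quotients $G/G$, $G/B$, $G/T$ and $T/T$ are taken for conjugation. We write $\Hom^*$ for the sum of all Ext groups, $\CC_Y$ for the constant sheaf on a closed subvariety $Y \subseteq G$, and $\delta$ for $\CC_{\{1\}}$. We set $n := \dim T$.

Convolution on $G$ is $\F * \F' := m_*(\F \boxtimes \F')$. It makes $\Shv(G/G)$ braided monoidal. The Riemann--Hilbert correspondence gives a continuous monoidal functor from $\Shv(G/G)$ to the center $\D(G/G)$ of $\D(G)$. Hence $\Shv(G/G)$ acts on any $G$-category by $G$-equivariant functors.

A sheaf on $T$ is \emph{monodromic} if it is a colimit of complexes whose cohomology sheaves are extensions of the $L_\chi$ with $\chi \in \oo$. A sheaf on $G$ is monodromic if its restriction to each coset $gT$ is. Let $\HH \subseteq \Shv(G/T)$ be the subcategory generated by constructible monodromic sheaves which are $N$-equivariant on both sides. Define $\HH^-$ in the same way, with $N^-$ on the left. For $\V \in \Shv(T/T)$, let $\V_B$ be its pullback to $B$, viewed as a sheaf on $G$.

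Let $E$ be the sum over $\chi \in \oo$ of the injective hulls of the $L_\chi$ among ind-local systems. It is $W$-equivariant, $\End^*_{T/T}(E) = \hat A$, and $\Hom^*(E, -)$ is conservative on monodromic sheaves. There is a $W$-invariant map $E \to \delta_T$ to the skyscraper at the identity, which induces isomorphisms on $\Hom^*$ from monodromic sheaves. The object $E_B$ is the monoidal unit of $\HH$.

\subsection{Character Sheaves}
Let $\hc(K) := \CC_N * K$. This is a monoidal functor from $\Shv(G/G)$ to the $N$-bi-equivariant objects of $\Shv(G/T)$. Its left adjoint is $\ch := p_*[2d]$, where $p: G/B \to G/G$ is the projection. Let $\Ch$ be the category of constructible $K$ with $\hc(K) \in \HH$, and let $\Z$ be its ind-completion. Finally, set $\Ind(\V) := \ch(\V_B)$, and let $\Res$ be the right adjoint of $\Ind$. We will use the following standard facts.

\begin{Proposition}\label{Standard}
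With this notation:
\begin{enumerate}
\item The natural map $\ch(\hc(K) * \F) \to K * \ch(\F)$ is an isomorphism, and $\delta$ is a summand of the Springer sheaf $\ch(\CC_N)$.
\item \cite{MV, Gin} The category $\Ch$ is closed under perverse truncations and subquotients, and it contains $\ch(\F)$ for every constructible $\F \in \HH$.
\item \cite{BYD} The functors $\Ind$ and $\Res$ are $t$-exact up to shift. By Braden's theorem, the left adjoint of $\Ind$ agrees with $\Res$ up to a shift and the action of the longest element of $W$. The sheaf $\Res\Ind(\V)$ has a filtration with subquotients $w\V$ for $w \in W$.
\item \cite{BBM, BY, LY} The functors $\CC_{N^-} * (-): \HH \to \HH^-$ and $\CC_N * (-): \HH^- \to \HH$ are equivalences which preserve constructibility. The second carries $!$-extensions from $N^-wB$ to $*$-extensions from $NwB$.
\end{enumerate}
\end{Proposition}

By (1) and (2), $\Z$ is an ideal in $\Shv(G/G)$ and is generated by the objects $\ch(\F)$ with $\F \in \HH$ constructible. Since the Grothendieck--Springer map is small, there are functorial isomorphisms $\Ind(w\V) \simeq \Ind(\V)$ for $\V$ pulled back from $T$. We twist these by the sign character, so that $\delta = \Ind(\delta_T)^W$. Set
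\[
\PP := \Ind(E), \qquad \one := \PP^W, \qquad \Theta := (\PP \otimes \sgn)^W.
\]

\begin{Lemma}\label{EndP}
We have $\End^*(\PP) = \hat A \rtimes W$ and $\hc(\one) \simeq E_B$, and $\one$ is a monoidal unit for $\Z$.
\end{Lemma}

\begin{proof}
By adjunction, the isomorphisms $\Ind(wE) \simeq \Ind(E)$ give a map $\bigoplus_w wE \to \Res(\PP)$. Both sides are ind-local systems by Proposition \ref{Standard}(3). Over the open subset of $T$ on which $W$ acts freely, $\Ind$ is pushforward along a $W$-torsor and this map is an isomorphism. It is therefore an isomorphism everywhere, so $\End^*(\PP)$ is a free $\hat A$-module with basis $W$. Restriction to the same open locus is injective on this module, and the relation $wa = w(a)w$ holds there. This proves the first claim.

The left adjoint of $\Ind$ carries $\Ch$ to monodromic sheaves. Hence $\PP \to \Ind(\delta_T)$, and its summand $\one \to \delta$, induce isomorphisms on $\Hom^*(K, -)$ for $K \in \Ch$. Taking $K = \ch(\F)$, we see that $\hc(\one) \to \CC_N$ induces isomorphisms on $\Hom^*(\F, -)$ for $\F \in \HH$. The same is true of $E_B \to \CC_N$, so $\hc(\one) \simeq E_B$. By Proposition \ref{Standard}(1), the map $\one * \ch(\F) \to \ch(\F)$ is then an isomorphism.
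\end{proof}

The object $\one$ acts on $\C^N$ by convolution with $E_B$, and $\C \mapsto \C^N$ is conservative \cite{BZGO}. So $\C$ has central character $\oo$ exactly when $\one \to \delta$ acts on $\C$ by an isomorphism, and in this case $\Z$ acts on $\C$.

The ring $\End^*(\one) = \hat A^W$ acts on every object of $\Z$ by convolution, and the left and right actions agree because $\Z$ is braided. On $\PP$, this action lands in the center $\hat A^W$ of $\End^*(\PP)$ and is the tautological one on the summand $\one$. It is thus the inclusion $\hat A^W \subseteq \hat A$.

\subsection{The Principal Block}
Let $\Z^{\pr}$ be the subcategory of $\Z$ generated by the $\Ind(L_\chi)$ with $\chi \in \oo$. It contains $\PP$, $\one$ and $\Theta$. Since $L_\chi$ has a finite resolution by summands of sums of copies of $E$, the compact objects of $\Z^{\pr}$ lie in the thick subcategory generated by $\PP$. In particular, $\Hom^*(\PP, -)$ is conservative on $\Z^{\pr}$.

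\begin{Lemma}\label{Blocks}
The category $\Z^{\pr}$ is an indecomposable direct summand of $\Z$.
\end{Lemma}

\begin{proof}
Let $K \in \Ch$ be a simple perverse sheaf. If $\Res(K) \simeq 0$, then by Proposition \ref{Standard}(3) we have $\Hom^*(\Ind(L_\chi), K) = 0 = \Hom^*(K, \Ind(L_\chi))$ for all $\chi$. Otherwise, $\Res(K)$ is a shift of a nonzero local system. By $t$-exactness, there is then a nonzero map to $K$ from the perverse shift of some $\Ind(L_\chi)$. That perverse sheaf is semisimple by smallness, so $K \in \Z^{\pr}$. Hence $\Z^{\pr}$ is a direct summand. It is indecomposable because the center of $\End^0(\PP)$ is the local ring $\hat\sO^W$.
\end{proof}

\begin{Lemma}\label{Duality}
If $K \in \Ch$ and $\Hom^*(\delta, K) = 0$, then $\Hom^*(K, \Theta) = 0$.
\end{Lemma}

\begin{proof}
We first show that $\Hom^*(\Theta, K) = 0$. Let $\V$ be the pushforward of $\Res(K)$ along $T/T \to T$, with its $W$-equivariant structure. By adjunction,
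\[
\Hom^*(\delta, K) = H^*(i_1^!\V)^W, \qquad \Hom^*(\Theta, K) = (\Hom^*_T(E, \V) \otimes \sgn)^W.
\]
The cohomology sheaves of $\V$ are monodromic local systems of finite rank. For such a local system with stalk $V$ at the identity, $i_1^!$ gives $V[-2n]$ and $\mathrm{RHom}_T(E, -)$ gives $V \otimes H^n(T)[-n]$. Since $W$ acts on $H^n(T)$ by $\sgn$, the two displayed spaces agree up to a shift.

By Lemma \ref{Blocks}, we may now assume that $K$ lies in the thick subcategory generated by $\PP$. Set $Q := \Hom^*(\PP, K)$. We have just shown that the sign component $Q^{\sgn}$ vanishes. The ring $\hat A \rtimes W$ has finite global dimension, and a projective resolution of $Q$ gives a convergent spectral sequence
\[
(\Ext^*_{\hat A}(Q, \hat A) \otimes \sgn)^W \Longrightarrow \Hom^*(K, \Theta).
\]
The group $W$ preserves the symplectic volume form on $T^*T^\vee$. Hence $\hat A^W$ is Gorenstein and $\mathrm{RHom}_{\hat A^W}(\hat A, \hat A^W) \simeq \hat A$ equivariantly. The left side is therefore $\Ext^*_{\hat A^W}(Q^{\sgn}, \hat A^W) = 0$.
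\end{proof}

\section{Stokes Data and Symbolic Powers}\label{Stokes}
For $k \geq 0$, consider the smooth variety
\[
Y_k := \{(a_1, b_1, \dots, a_k, b_k) \in (N \times N^-)^k : a_1b_1 \cdots a_kb_k \in N^-TN\}
\]
of dimension $2kd$. Let $\nu: Y_k \to T$ record the $T$-component of the product, and set
\[
\widetilde Y_k := \{(y, \lambda) \in Y_k \times \LT : \nu(y) = e^{2\pi i\lambda}\}.
\]
The torus $T$ acts on $Y_k$ by conjugation, and the identity is the only fixed point. Let $\mathbb{L} := \exp_!\CC$ be the universal local system on $T$, a sheaf of free $\sO$-modules of rank one. The compactly supported equivariant cohomology
\[
\mathsf{H}_k := H^*_{T, c}(Y_k, \nu^*\mathbb{L})
\]
is an $A$-module, and restriction to the fixed point gives a map $\mathsf{H}_k \to A$. Write $\Delta := \prod_{\alpha > 0}\alpha$.

\begin{Theorem}\label{Betti}
The module $\mathsf{H}_k$ is free over $\sS$, and restriction identifies it with $\Delta^k J_k$.
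\end{Theorem}

We prove this in Section \ref{Localization}. The main input is the following proposition.

\begin{Proposition}\label{Even}
The homology of $\widetilde Y_k$ is concentrated in even degrees.
\end{Proposition}

\subsection{Irregular Connections}
Set $r := k + 1$, and fix $\xi \in \LT$ on which every positive root takes a positive real value. Let $z$ be a coordinate on $\mathbb{P}^1$, let $u := z^{-1}$, and let $G_j \subseteq G[[u]]$ be the kernel of reduction modulo $u^j$. We write a connection on the formal punctured disc at infinity as $\mathrm{d} - \mathfrak{a}\,\mathrm{d}z/z$ with $\mathfrak{a} \in \LG((u))$. Gauge transformations in $G[[u]]$ act on the class of $\mathfrak{a}$ in $\LG((u))/\LG[[u]]$ by the adjoint action. The stabilizer of $\xi z^r$ in $G_1$ is $\Gamma := (T[[u]] \cap G_1)G_r$.

Let $\M$ be the stack classifying a $G$-bundle $\mathcal{E}$ on $\mathbb{P}^1$, a $\Gamma$-level structure at infinity, and a connection on $\mathcal{E}|_{\mathbb{A}^1}$ such that
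\[
\mathfrak{a} \in \xi z^r + \LG[[u]]
\]
in the formal trivializations compatible with the level structure. Because $\xi$ is regular, exactly one of these trivializations puts $\mathfrak{a}$ in the \emph{normal form} $\xi z^r + \lambda$ with $\lambda \in \LT$. This is true over any base ring.

We recall the Stokes classification; see \cite[Section 4]{Boa1} and \cite[Appendix A]{Boa2}. Consider germs at infinity of meromorphic connections with a framing of the fiber and the above normal form. Up to isomorphism, they correspond bijectively to tuples of Stokes multipliers $S_1, \dots, S_{2r}$, with $S_i \in N$ for $i$ odd and $S_i \in N^-$ for $i$ even. The multipliers depend holomorphically on parameters. With a suitable orientation convention, the local monodromy is conjugate to $e^{2\pi i\lambda}S_{2r} \cdots S_1$.

\begin{Lemma}\label{RH}
The stack $\M$ is a smooth separated algebraic space, and its analytification is isomorphic to $\widetilde Y_k$.
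\end{Lemma}

\begin{proof}
The normal form shows that a horizontal section of $\operatorname{ad}\mathcal{E}$ which vanishes at infinity is zero, and that objects of $\M$ have no automorphisms. So $\M$ is an algebraic space, locally of finite type. Suppose that two families over a discrete valuation ring are generically isomorphic. The isomorphism is the identity in the normal form trivializations. It therefore extends over the generic point of the special fiber of $\mathbb{P}^1$, and hence over all of $\mathbb{P}^1$ by normality. Thus $\M$ is separated.

Let $\operatorname{ad}_\Gamma\mathcal{E} \subseteq \operatorname{ad}\mathcal{E}$ be the subsheaf of sections lying in $\operatorname{Lie}\Gamma$ at infinity. Deformations are controlled by the complex
\[
\operatorname{ad}_\Gamma\mathcal{E} \longrightarrow \operatorname{ad}\mathcal{E} \otimes \Omega^1(\infty)
\]
given by the connection. By Serre duality, its second hypercohomology is dual to the space of horizontal sections of $\operatorname{ad}\mathcal{E}(-\infty)$, which is zero. So $\M$ is smooth. The Lie algebra of $\Gamma$ has codimension $r\dim G - (r - 1)n$ in $\LG[[u]]$, and Riemann--Roch gives $\dim\M = (r - 1)(\dim G - n) = 2kd$.

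A germ at infinity extends to a connection which is regular on $\mathbb{A}^1$ exactly when its monodromy is trivial, and the extension is unique. Triviality of the monodromy says that
\[
S_{2r - 1} \cdots S_2 = S_{2r}^{-1}e^{-2\pi i\lambda}S_1^{-1}.
\]
Thus the assignment $((S_{2r - 1}, \dots, S_2), -\lambda)$ defines a holomorphic bijection from $\M$ to $\widetilde Y_k$. Both are complex manifolds of dimension $2kd$, so it is an isomorphism.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Even}]
Let $I$ and $I^+$ be the preimages of $B$ and $N$ in $G[[u]]$. A $\Gamma$-level structure determines a reduction of $\mathcal{E}$ to $B$ at infinity. By the Birkhoff decomposition, bundles with such a reduction are classified by $\mu \in X_\bullet(T)$. Their stack is an increasing union of open substacks, each obtained from the previous one by adding one closed point. This stratifies $\M$ by locally closed subspaces $\M_\mu$.

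It suffices to show that each $\M_\mu$ is smooth and contractible. Indeed, by Lemma \ref{RH}, $\widetilde Y_k$ is then built by successively adding contractible closed complex submanifolds. By the Gysin sequence, each step adds one homology class of even degree.

The bundle indexed by $\mu$ has a standard formal trivialization at infinity. In it, the connections which are regular on $\mathbb{A}^1$ are those with $\mathfrak{a} \in \mu + V_\mu$, where $V_\mu := \Ad(z^\mu)(z\LG[z])$. The automorphism group of the bundle with its reduction is $T \ltimes U_\mu$, where $U_\mu \subseteq I^+$ is a finite dimensional unipotent group. The level structures inducing the given reduction form $I/\Gamma$. Using $T$ to move the level structure into $I^+/\Gamma$, we obtain $\M_\mu = Z_\mu/U_\mu$, where
\[
Z_\mu := \{(g, \mathfrak{a}) \in I^+/\Gamma \times (\mu + V_\mu) : \mathfrak{a} \equiv \Ad(g)(\xi z^r) \bmod \LG[[u]]\}.
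\]

Consider the components of $\Ad(g)(\xi z^r)$ in the lines $\LG_\alpha z^j$, where either $1 \leq j < r$, or $j = r$ and $\alpha > 0$. We claim that they form a system of coordinates on the affine space $I^+/\Gamma$. Their differentials form a basis at the base point, since $\xi$ is regular. They are also homogeneous of positive degree for the principal grading, which contracts $I^+/\Gamma$ to the base point. The claim follows.

The only other components of $\Ad(g)(\xi z^r)$ modulo $\LG[[u]]$ lie in $z\LT[z]$. The space $V_\mu$ is spanned by $z\LT[z]$ and certain lines $\LG_\alpha z^j$. Hence the condition $\Ad(g)(\xi z^r) \in V_\mu + \LG[[u]]$ is the vanishing of a subset of our coordinates. When it holds, $\mathfrak{a}$ ranges over a torsor for the finite dimensional vector space $V_\mu \cap \LG[[u]]$. So $Z_\mu$ is an affine space. The group $U_\mu$ acts freely on it, and therefore $\M_\mu$ is smooth and contractible.
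\end{proof}

\subsection{Localization}\label{Localization}
By Poincar\'e duality and Proposition \ref{Even}, $H^*_c(Y_k, \nu^*\mathbb{L}) = H^*_c(\widetilde Y_k)$ is even. The spectral sequence for equivariant cohomology therefore degenerates, and $\mathsf{H}_k$ is free over $\sS$. By the localization theorem, $\mathsf{H}_k \to A$ is injective and becomes an isomorphism after inverting $\Delta$. We first compute its image in rank one.

\begin{Lemma}\label{RankOne}
If $G = \mathrm{SL}_2$, then $\mathsf{H}_k = \alpha^k\qq_\alpha^k$.
\end{Lemma}

\begin{proof}
Define polynomials $p_m$ in $z_1, \dots, z_m$ by $p_{-1} = 0$, $p_0 = 1$ and $p_m = z_mp_{m - 1} + p_{m - 2}$. Let $V_m \subseteq \mathbb{A}^m$ be the locus where $p_m \neq 0$. Multiplying matrices shows that $Y_k = V_{2k}$ and $\nu = \alpha^\vee(p_{2k})$. The torus acts on $z_i$ by $\alpha$ for $i$ odd and by $-\alpha$ for $i$ even. In particular, $V_{2k - 1} \simeq \mathbb{G}_m \times W_k$, where $W_k := \{p_{2k - 1} = 1\}$ and $T$ acts on $\mathbb{G}_m$ through $\alpha$.

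Decomposing $V_m$ according to whether $p_{m - 1}$ vanishes gives
\begin{equation}\label{Recursion}
V_m = (V_{m - 2} \times \mathbb{A}^1) \sqcup (V_{m - 1} \times \mathbb{G}_m)
\end{equation}
for $m \geq 2$. Here $p_m$ equals $p_{m - 2}$ on the first piece, which is closed, and is the coordinate on $\mathbb{G}_m$ on the second. The variety $V_{2k - 2}$ has one fixed point, so it has Euler characteristic one. Taking $m = 2k - 1$ and passing to the quotient by $T$, we get $\chi(W_k) = \chi(W_{k - 1}) + 1$. Since $W_1$ is a point, $\chi(W_k) = k$.

Now take $m = 2k$. The closed piece of \eqref{Recursion} contains the fixed point, and its cohomology restricts isomorphically onto $\alpha\mathsf{H}_{k - 1}$. The cohomology of the open piece is a shift of $H^*_c(W_k)$, on which $\qq_\alpha$ acts by zero. Since $\mathsf{H}_k$ is torsion-free, we get an exact sequence
\[
0 \to \mathsf{H}_k \to \alpha\mathsf{H}_{k - 1} \to H^*_c(W_k) \to 0.
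\]
By induction, $\mathsf{H}_{k - 1} \cong \qq_\alpha^{k - 1}$, so $\mathsf{H}_{k - 1}/\qq_\alpha\mathsf{H}_{k - 1}$ has dimension $k$. As $\dim H^*_c(W_k) \geq \chi(W_k) = k$, we conclude that $\mathsf{H}_k = \alpha\qq_\alpha\mathsf{H}_{k - 1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Betti}]
Since $\mathsf{H}_k$ is free over $\sS$, it is the intersection of its localizations at the height one primes of $\sS$. At a prime which does not contain a root, the localization is that of $A$. At the prime $(\alpha)$, the localization theorem lets us replace $Y_k$ by the fixed locus of $(\ker\alpha)^\circ$. This locus is the variety $Y_k$ for $\mathrm{SL}_2$, on which $T$ acts through $\alpha$ and $\nu$ factors through $\alpha^\vee$. By Lemma \ref{RankOne} and flat base change, the localization of $\mathsf{H}_k$ at $(\alpha)$ is that of $\alpha^k\qq_\alpha^k$.

Finally, $A/\qq_\alpha^k$ is filtered by free $\sS/(\alpha)$-modules. Hence $\qq_\alpha^k$ is the intersection of its localization at $(\alpha)$ with $A$, and the intersection of all of the localizations is $\Delta^kJ_k$.
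\end{proof}

\subsection{Finite Generation}
The following is known in the setting of \cite{GKO}; we include a short proof.

\begin{Proposition}\label{FiniteGeneration}
The ring $R$ is finitely generated, and $\bigoplus_k J_k$ is a finite $R$-module.
\end{Proposition}

\begin{proof}
The variety $T^*T^\vee/W$ has quotient singularities and trivial canonical class. Along the image of each component of the zero locus of $\qq_\alpha$, it generically has an $A_1$ singularity. The corresponding exceptional divisor has discrepancy zero, and its valuation is half of the $\qq_\alpha$-adic order along that component.

By \cite[Corollary 1.4.3]{BCHM}, there is a projective birational morphism $Y \to T^*T^\vee/W$ with $Y$ $\mathbb{Q}$-factorial whose exceptional divisors are exactly these. Let $D$ be their sum. The morphism is crepant, so $Y$ is klt with trivial canonical class, and by \cite[Corollary 1.3.2]{BCHM} the ring $\bigoplus_m\Gamma(Y, -mD) = \bigoplus_m R_{2m}$ is finitely generated. The domain $\bigoplus_k J_k$ is integral over this subring, which is its ring of invariants for $W \times \{\pm 1\}$. It is therefore a finite module over it, and so is the submodule $R$.
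\end{proof}

\section{The Ring of Central Maps}\label{RingSection}
\subsection{Identification with the Full Twist}

\begin{Proposition}\label{Twist}
There is an isomorphism $\hc(\Theta) \simeq \CC_N * \CC_{N^-} * E_B[2d]$.
\end{Proposition}

\begin{proof}
By Proposition \ref{Standard}(4), we may write $\hc(\Theta) = \CC_N * \F$ with $\F \in \HH^-$. Let $\F' \in \HH$ be a constructible $*$-extension from a cell $NwB$ with $w \neq 1$. By base change, $\Hom^*(\delta, \ch(\F'))$ is a shift of the $B$-equivariant cohomology of the costalk of $\F'$ at the identity, and this costalk is zero. Lemma \ref{Duality} then gives
\[
\Hom^*(\F', \hc(\Theta)) = \Hom^*(\ch(\F'), \Theta) = 0.
\]
By Proposition \ref{Standard}(4), it follows that the $!$-restriction of $\F$ to $N^-wB$ vanishes for $w \neq 1$. So $\F$ is a $*$-extension from the open cell, that is, $\F = \CC_{N^-} * \V_B$ for some monodromic $\V \in \Shv(T/T)$.

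Since $B$ has codimension $d$ in $N^-B$, we have isomorphisms of $\hat A$-modules
\[
\hat A \cong \Hom^*(\PP, \Theta) = \Hom^*(E_B, \CC_N * \F) = \Hom^*(E_B, \F) = \Hom^*(E, \V[-2d]).
\]
The generator is a map $E \to \V[-2d]$ which induces an isomorphism on $\Hom^*(E, -)$. It is therefore an isomorphism.
\end{proof}

\begin{Corollary}\label{Invertible}
The object $\Theta$ is invertible, and $\Theta^k \in \Z^{\pr}$ for every integer $k$.
\end{Corollary}

\begin{proof}
By Propositions \ref{Twist} and \ref{Standard}(4), convolution with $\hc(\Theta)$ is an equivalence of $\HH$ which preserves constructibility. Since $\Theta * \ch(\F) \simeq \ch(\hc(\Theta) * \F)$, convolution with $\Theta$ permutes a set of compact generators of $\Z$. By adjunction, the map $\Hom^*(\ch(\F), K) \to \Hom^*(\Theta * \ch(\F), \Theta * K)$ is the bijection
\[
\Hom^*(\F, \hc(K)) \to \Hom^*(\hc(\Theta) * \F, \hc(\Theta) * \hc(K)).
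\]
So convolution with $\Theta$ is an equivalence of $\Z$, and $\Theta$ is invertible.

This equivalence carries $\Z^{\pr}$ to an indecomposable direct summand of $\Z$, by Lemma \ref{Blocks}. That summand contains the nonzero object $\Theta * \one$ of $\Z^{\pr}$, so it is $\Z^{\pr}$.
\end{proof}

\subsection{Computation of the Ring}
For $k \geq 0$, set $\mathsf{M}_k := \Hom^*(\PP * \Theta^k, \one)$. This is a module for $\End^*(\PP) = \hat A \rtimes W$, and $\mathsf{M}_k^W = \Hom^*(\Theta^k, \one)$.

\begin{Lemma}\label{Abstract}
Up to a shift of the grading, $\mathsf{M}_k \cong \hat J_k$ as $\hat A$-modules. In particular, $\mathsf{M}_k$ is torsion-free.
\end{Lemma}

\begin{proof}
Set $\F := \hc(\Theta)^k$, so that $\PP * \Theta^k = \ch(\F)$. By adjunction,
\[
\mathsf{M}_k = \Hom^*(\F, E_B) = \Hom^*_{T/T}(\F|_T, E).
\]
Because $E_B$ is the unit of $\HH$, the action of $\hat A$ may be computed through the second variable.

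The restriction of $\F$ to $N^-TN$ descends to $N^- \times T$, and it is equivariant for a cocharacter of $T$ which contracts $N^-$. By the contraction principle, $\F|_T$ is the $*$-pushforward of $\F|_{N^-TN}$ to $T$. On the other hand, by Proposition \ref{Twist}, $\F$ is a shift of the pushforward of $E_B$ along the multiplication map $(N \times N^-)^k \times B \to G$. The preimage of $N^-TN$ under this map is $Y_k \times B$. So, up to a shift, $\F|_T$ is the pushforward of $\CC \boxtimes E$ along
\[
Y_k \times T \to T, \qquad (y, t) \mapsto \nu(y)t.
\]
This pushforward is $\mathcal{K} \otimes_\sO E$, where $\mathcal{K} := \mathrm{R}\Gamma(Y_k, \nu^*\mathbb{L}^{-1})$ is viewed as a constructible complex of $\sO$-modules on $BT$.

For any such complex $\mathcal{K}$, with $\sO$-linear dual $\mathcal{K}^\vee$, the natural map
\[
H^*_T(\mathcal{K}^\vee) \otimes_A \hat A \longrightarrow \Hom^*_{T/T}(\mathcal{K} \otimes_\sO E, E)
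\]
is an isomorphism. Indeed, it is one for the constant sheaf $\sO$, which generates these complexes as a thick subcategory. In our case, Poincar\'e duality identifies $H^*_T(\mathcal{K}^\vee)$ with a shift of $\mathsf{H}_k$. The claim now follows from Theorem \ref{Betti}. (Exchanging $\mathbb{L}$ and $\mathbb{L}^{-1}$ has no effect, since $J_k$ is stable under inversion on $T^\vee$.)
\end{proof}

\begin{proof}[Proof of Theorem \ref{Ring}]
The first claim follows from Proposition \ref{Twist} and Corollary \ref{Invertible}. By Lemma \ref{EndP}, $\mathsf{M}_0 = \hat A$, and both $\Hom^*(\Theta, \one)$ and $\Hom^*(\one, \Theta)$ are the sign component $\hat A^{\sgn}$. For $f \in \hat A^{\sgn}$, both composites of the two maps given by $f$ equal $f^2 \in \hat A^W$. Hence the map $\mathsf{M}_0 \to \mathsf{M}_k$ sending $a$ to $a * f^{*k}$ becomes an isomorphism after inverting $f^2$.

Apply this to $f = \Delta$. Since $\mathsf{M}_k$ is torsion-free, there is a unique $\hat A$-linear embedding
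\[
\theta_k: \mathsf{M}_k \to \hat A[\Delta^{-1}], \qquad \theta_k(a * \Delta^{*k}) = a\Delta^k.
\]
It preserves degrees, and it is $W$-equivariant up to $\sgn^k$. After inverting $\Delta^2$, every element of $\mathsf{M}_l^W$ is a multiple of $\Delta^{*l}$ by an element of $\hat A^W[\Delta^{-2}]$. Therefore $\theta_{k + l}(m * g) = \theta_k(m)\theta_l(g)$ for $m \in \mathsf{M}_k$ and $g \in \mathsf{M}_l^W$.

In particular, $\theta_k(a * f^{*k}) = af^k$ for every $f \in \hat A^{\sgn}$. So $\theta_k(\mathsf{M}_k)$ agrees with $\hat A$ outside the zero locus of $\hat A^{\sgn}$. This locus consists of points with nontrivial stabilizer in $W$, so it has codimension at least two. By Lemma \ref{Abstract}, $\theta_k(\mathsf{M}_k) = v\hat J_k$ for some $v$ in the total ring of fractions of $\hat A$. The ideal $\hat J_k$ also agrees with $\hat A$ in codimension one, so $v$ is a unit. We conclude that
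\begin{equation}\label{Modules}
\theta_k: \mathsf{M}_k \xrightarrow{\sim} \hat J_k.
\end{equation}
Taking $W$-invariants gives the required isomorphism of rings.
\end{proof}

\begin{Remark}\label{Commute}
For $f \in \hat R_k$, the maps $f * \id_\Theta$ and $\id_\Theta * f$ from $\Theta^{k + 1}$ to $\Theta$ agree. Indeed, they lie in a torsion-free module, so as above we may invert $\Delta^2$ and assume that $f = \Delta$. The two maps then have the same composite with the invertible map $\Delta: \Theta \to \one$. We use this below without comment.
\end{Remark}

\section{The Spectral Decomposition}\label{SpectralSection}
\subsection{Ampleness of the Full Twist}
The module $M(c, c')$ of Theorem \ref{Spectral} is defined for objects of any module category over $\Z$. Let $f \in \hat R_m$ be homogeneous. In degrees $k \geq m$, and up to shifts of the gradings, there is an exact sequence
\begin{equation}\label{Exact}
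0 \to M(c, c')/fM(c, c') \to M(c, \Cone(f) * c') \to \ker(f|_{M(c, c')}) \to 0.
\end{equation}
Suppose that $M(c, c')$ is finitely generated in large degrees. Then so is $M(c, \Cone(f) * c')$. By Nakayama's lemma, the support in $\hat\X$ of the latter module is the intersection of the support of the former with the zero locus of $f$.

\begin{proof}[Proof of \eqref{Koszul}]
The map $\hat\X \to \operatorname{Spec}\hat A^W$ is proper, and $\hat A^W$ has a unique maximal homogeneous ideal. Hence every nonempty closed $\mathbb{G}_m$-stable subset of $\hat\X$ meets $\X_\oo$, and so the $\X_{f_i}$ cover $\hat\X$.

Set $K := \Cone(f_1) * \cdots * \Cone(f_r)$. By \eqref{Modules} and Proposition \ref{FiniteGeneration}, the module $M(\PP, \one) = \bigoplus_k\hat J_k$ is finitely generated. Applying \eqref{Exact} repeatedly, we see that $M(\PP, K)$ is finitely generated in large degrees and has empty support. Thus $\Hom^*(\PP, \Theta^{-k} * K) = 0$ for large $k$. The object $\Theta^{-k} * K$ is an iterated cone of powers of $\Theta$, so it lies in $\Z^{\pr}$ by Corollary \ref{Invertible}. It therefore vanishes, and so does $K$.
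\end{proof}

\subsection{Gluing}
For homogeneous $f \in \hat R_m$, set
\[
\one[f^{-1}] := \operatorname{colim}\big(\one \xrightarrow{f} \Theta^{-m}[|f|] \xrightarrow{f} \Theta^{-2m}[2|f|] \to \cdots\big),
\]
and write $c[f^{-1}] := \one[f^{-1}] * c$. By Remark \ref{Commute}, $f$ acts invertibly on $\one[f^{-1}]$. So $c \mapsto c[f^{-1}]$ is a continuous $G$-equivariant localization onto the subcategory $\C[f^{-1}]$ of objects on which $f$ is invertible. Its kernel is generated by the objects $\Cone(f) * c$.

\begin{proof}[Proof of Theorem \ref{Spectral}]
If $\X_g \subseteq \X_f$, then $f$ divides a power of $g$, so $\C[g^{-1}] \subseteq \C[f^{-1}]$. This gives the first claim of (1). The objects $c[f_I^{-1}]$, for all subsets $I$, form a cube whose total fiber is the convolution of $c$ with the fibers of the maps $\one \to \one[f_i^{-1}]$. The $i$th fiber is generated under colimits by shifts of the objects $\Theta^k * \Cone(f_i)$. By \eqref{Koszul}, the total fiber therefore vanishes, and
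\begin{equation}\label{Cech}
c \xrightarrow{\sim} \lim_{I \neq \emptyset} c[f_I^{-1}].
\end{equation}
Thus the functor in (1) is fully faithful. Localization commutes with finite limits, so any compatible family $(c_I)$ is the image of its limit. This proves (1).

If $c$ is compact, then $\Hom^*(c, c'[f_I^{-1}])$ is the space of sections over $\X_{f_I}$ of the sheaf associated to $M(c, c')$. Applying $\Hom^*(c, -)$ to \eqref{Cech} for $c'$ gives a spectral sequence whose first page is the \v{C}ech complex of this sheaf. This proves (2).

For (3), set $c_j := \Cone(f_1) * \cdots * \Cone(f_j) * c'$. Each graded piece of $M(c, c_j)$ in the variable $k$ is finitely generated over $\hat A^W$, and $c_r \simeq 0$. If $M(c, c_j)$ is finitely generated, then by \eqref{Exact} so is $M(c, c_{j - 1})/f_jM(c, c_{j - 1})$. By the graded Nakayama lemma, so is $M(c, c_{j - 1})$. Descending induction on $j$ proves (3).

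For (4), let $Z \subseteq \X_\oo$ be closed and $\mathbb{G}_m$-stable. Choose homogeneous $g_1, \dots, g_s \in \hat R$ which cut out $Z$ in $\hat\X$, and include among them free generators $e_1, \dots, e_n$ of $\sS^W$. Set $K := \Cone(g_1) * \cdots * \Cone(g_s)$, and let $\C \subseteq \D(G)$ be the $G$-category generated by $K$. Then $\C[f^{-1}] \simeq 0$ if and only if $K[f^{-1}]$ has zero image in $\D(G)$.

We claim that this happens only if $K[f^{-1}] \simeq 0$ in $\Z$. Forgetting equivariance and then averaging over $G$ is, up to a shift, convolution with $\Cone(e_1) * \cdots * \Cone(e_n)$. Each $g_i$ acts nilpotently on $\Cone(g_i)$, so each $e_i$ acts nilpotently on $K[f^{-1}]$. Convolution with the cone of a nilpotent map kills no nonzero object, and the claim follows.

It remains to decide when $K[f^{-1}]$ vanishes. If $\X_f$ is disjoint from $Z$, a power of $f$ lies in the ideal generated by the $g_i$, so $K[f^{-1}] \simeq 0$. For the converse, fix $\chi \in \oo$. The local system $L_\chi$ is obtained from its injective hull by taking successive fibers of local coordinates on $T^\vee$ at $\chi$. Hence $M(\Ind(L_\chi), \one)$ is obtained from the $\chi$-component of $\bigoplus_k\hat J_k$ by exact sequences like \eqref{Exact}. It is thus finitely generated, and its support contains $\X_\oo$. By \eqref{Exact}, $M(\Ind(L_\chi), K)$ has support $Z$. Since $\Ind(L_\chi)$ is compact, $K[f^{-1}]$ is nonzero whenever $\X_f$ meets $Z$. So $\C$ has support $Z$.
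\end{proof}

The proofs of (1), (2) and (3) apply to any module category over $\Z$, and in particular to $\C^N$.

\subsection{Soergel Bimodules}

\begin{proof}[Proof of Theorem \ref{Parity}]
Take $\oo = \{1\}$, and let $\HH^0$ be the variant of $\HH$ without equivariance for conjugation by $T$. By \cite{BY} and \cite{BR}, the completed monodromic Hecke category is monoidally equivalent to the bounded homotopy category of completed Soergel bimodules, and products of free-monodromic standard objects correspond to Rouquier complexes. Verdier duality embeds the opposite of this category into $\HH^0$. It takes the unit to $E_B$ and, by Proposition \ref{Twist}, takes $F_\tau$ to $\hc(\Theta)$. Let $c_\beta$ be the image of $F_\beta$. The completion of $H(\beta\tau^k)$ is then
\[
\Hom^*_{\HH^0}(\Theta^k * c_\beta, E_B).
\]

The $T$-equivariant version of this space for the trivial braid is $\mathsf{M}_k = \hat J_k$. Forgetting equivariance amounts to a Koszul reduction with respect to $\LT^* \subseteq \sS$. By Theorem \ref{Betti}, a basis of $\LT^*$ is a regular sequence on $\hat J_k$, so the result is $\hat J_k/\LT^*\hat J_k$. This is concentrated in even degrees. Completion is faithful on finitely generated graded modules, so $H(\tau^k)$ is even as well.

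For any $\beta$ and any integer $k$, the displayed space is finitely generated over $\hat\sO$, and hence over $\hat A^W$. The last claim therefore follows from Theorem \ref{Spectral}(3), applied to $\HH^0$.
\end{proof}

\subsection{The Nondegenerate Chart}
Assume that $G$ is semisimple and simply connected. For a simple root $\alpha$, let $P_\alpha$ be the corresponding minimal parabolic and set $Q_\alpha := [P_\alpha, P_\alpha]$. We recall three facts from \cite[Proposition 1.3 and Section 1.4]{Gan}. First, the Whittaker category $\D(N^-_\psi\backslash G/N)$ is equivalent to $\D(T)$, and the averaging functor $\Av_!^\psi$ into it kills $Q_\alpha$-equivariant objects. Second, the kernel $\C_{\mathrm{deg}}$ of the nondegenerate quotient is the $G$-subcategory generated by the $Q_\alpha$-equivariant objects for all $\alpha$. Third, if $\F \in \D(N\backslash G/N)$ is eventually coconnective and $\Av_!^\psi(\F) \simeq 0$, then $\F * \C^N \subseteq \C_{\mathrm{deg}}$.

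\begin{proof}[Proof of Theorem \ref{Chart}]
We show that the kernel of $\C \to \C[\eta^{-1}]$ is $\C_{\mathrm{deg}}$.

First we show that the kernel is contained in $\C_{\mathrm{deg}}$. The monodromic part of the Whittaker category is generated by its simple objects, which correspond to the $L_\chi$. Convolution with the costandard object of a simple reflection carries these simple objects to simple objects. Indeed, for a rank one local system on the cell, either the extension is clean, or it has one $Q_\alpha$-equivariant constituent and one constituent supported on $B$. By Proposition \ref{Twist}, $\hc(\Theta)$ is a product of such costandard objects. Since $\Theta$ is central, it preserves monodromy, so $\Theta * L_\chi \simeq L_\chi$.

As $\End^*(L_\chi)$ is finite dimensional, every homogeneous $f \in \hat R_k$ with $|f| > 0$ acts nilpotently on $L_\chi$. If $k > 0$ and $|f| = 0$, then $f$ is divisible by $\prod_{\alpha > 0}(1 - e^{\alpha^\vee})^k$, so $f^2$ is divisible by $\eta$ in $\hat R$. If $\eta$ acted on $L_\chi$ by zero, we would therefore have $L_\chi[f^{-1}] \simeq 0$ for all $f$, contradicting \eqref{Cech}. So $\eta$ is invertible on each $L_\chi$, and $\Cone(\eta)$ acts by zero on the monodromic Whittaker category.

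It follows that $\Av_!^\psi(\hc(\Cone(\eta))) \simeq 0$. The object $\hc(\Cone(\eta))$ is cohomologically bounded, so $\Cone(\eta) * \C^N \subseteq \C_{\mathrm{deg}}$. Since $\C^N$ generates $\C$ as a $G$-category \cite{BZGO}, the kernel is contained in $\C_{\mathrm{deg}}$.

Conversely, the $Q_\alpha$-equivariant objects of $\C$ are generated by those of the form $\CC_{Q_\alpha} * E_B * c$. The sheaf $\CC_{Q_\alpha} * E_B$ is generated under colimits and shifts by perverse sheaves $\F$ which are shifts of $Q_\alpha$-equivariant rank one local systems on $P_\alpha$. It suffices to show that $\eta$ acts by zero on each such $\F$.

Let $N_{-\alpha} := N^- \cap P_\alpha$. The sheaf $\CC_{N^-} * \F$ is the pushforward of a shifted local system along the affine morphism $N^- \times^{N_{-\alpha}} P_\alpha \to G$, whose source has dimension $\dim P_\alpha + d - 1$. By Artin's vanishing theorem, $\CC_{N^-} * \F[d]$ lies in perverse degrees at most $-1$. By the same theorem, the functors $\CC_N * (-)[d]$ and $\CC_{N^-} * (-)[d]$ are right $t$-exact. Proposition \ref{Twist} now shows that $\Theta^2 * \F$ lies in perverse degrees at most $-1$. The degree zero map $\eta: \Theta^2 * \F \to \F$ therefore vanishes.
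\end{proof}

\begin{thebibliography}{BCHM}
\bibitem[Bal]{Bal} P. Balmer, \emph{Spectra, spectra, spectra: tensor triangular spectra versus Zariski spectra of endomorphism rings}, Algebr. Geom. Topol. 10 (2010).
\bibitem[BBM]{BBM} A. Beilinson, R. Bezrukavnikov and I. Mirkovi\'c, \emph{Tilting exercises}, Mosc. Math. J. 4 (2004).
\bibitem[BZG]{BZG} D. Ben-Zvi and S. Gunningham, \emph{Symmetries of categorical representations and the quantum Ng\^o action}, arXiv:1712.01963.
\bibitem[BZGO]{BZGO} D. Ben-Zvi, S. Gunningham and H. Orem, \emph{Highest weights for categorical representations}, arXiv:1608.08273.
\bibitem[BBMY]{BBMY} R. Bezrukavnikov, P. Boixeda Alvarez, M. McBreen and Z. Yun, \emph{Non-abelian Hodge moduli spaces and homogeneous affine Springer fibers}, arXiv:2209.14695.
\bibitem[BFO]{BFO} R. Bezrukavnikov, M. Finkelberg and V. Ostrik, \emph{Character $D$-modules via Drinfeld center of Harish-Chandra bimodules}, Invent. Math. 188 (2012).
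\bibitem[BR]{BR} R. Bezrukavnikov and S. Riche, \emph{A topological approach to Soergel theory}, in Representation Theory and Algebraic Geometry, Birkh\"auser (2022).
\bibitem[BT]{BT} R. Bezrukavnikov and K. Tolmachov, \emph{Monodromic model for Khovanov--Rozansky homology}, J. Reine Angew. Math. 787 (2022).
\bibitem[BYD]{BYD} R. Bezrukavnikov and A. Yom Din, \emph{On parabolic restriction of perverse sheaves}, Publ. Res. Inst. Math. Sci. 57 (2021).
\bibitem[BY]{BY} R. Bezrukavnikov and Z. Yun, \emph{On Koszul duality for Kac--Moody groups}, Represent. Theory 17 (2013).
\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon and J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).
\bibitem[Boa1]{Boa1} P. Boalch, \emph{Quasi-Hamiltonian geometry of meromorphic connections}, Duke Math. J. 139 (2007).
\bibitem[Boa2]{Boa2} P. Boalch, \emph{Geometry and braiding of Stokes data; fission and wild character varieties}, Ann. of Math. 179 (2014).
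\bibitem[CYD]{CYD} T.-H. Chen and A. Yom Din, \emph{A formula for the geometric Jacquet functor and its character sheaf analogue}, Geom. Funct. Anal. 27 (2017).
\bibitem[EH1]{EH1} B. Elias and M. Hogancamp, \emph{On the computation of torus link homology}, Compos. Math. 155 (2019).
\bibitem[EH2]{EH2} B. Elias and M. Hogancamp, \emph{Categorical diagonalization of full twists}, arXiv:1801.00191.
\bibitem[Gan]{Gan} T. Gannon, \emph{The universal category $\mathcal{O}$ and the Gelfand-Graev action}, arXiv:2309.12816.
\bibitem[Gan2]{Gan2} T. Gannon, \emph{Classification of nondegenerate $G$-categories}, with an appendix joint with G. Stefanich, arXiv:2206.11247.
\bibitem[Gin]{Gin} V. Ginzburg, \emph{Admissible modules on a symmetric space}, Ast\'erisque 173--174 (1989).
\bibitem[GKM]{GKM} M. Goresky, R. Kottwitz and R. MacPherson, \emph{Purity of equivalued affine Springer fibers}, Represent. Theory 10 (2006).
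\bibitem[GH]{GH} E. Gorsky and M. Hogancamp, \emph{Hilbert schemes and $y$-ification of Khovanov--Rozansky homology}, Geom. Topol. 26 (2022).
\bibitem[GKO]{GKO} E. Gorsky, O. Kivinen and A. Oblomkov, \emph{The affine Springer fiber--sheaf correspondence}, arXiv:2204.00303.
\bibitem[GNR]{GNR} E. Gorsky, A. Negu\c{t} and J. Rasmussen, \emph{Flag Hilbert schemes, colored projectors and Khovanov--Rozansky homology}, Adv. Math. 378 (2021).
\bibitem[Hai]{Hai} M. Haiman, \emph{Hilbert schemes, polygraphs and the Macdonald positivity conjecture}, J. Amer. Math. Soc. 14 (2001).
\bibitem[HL]{HL} Q. P. Ho and P. Li, \emph{Graded character sheaves, HOMFLY-PT homology, and Hilbert schemes of points on $\CC^2$}, arXiv:2305.01306.
\bibitem[Hog]{Hog} M. Hogancamp, \emph{Khovanov--Rozansky homology and higher Catalan sequences}, arXiv:1704.01562.
\bibitem[Kiv]{Kiv} O. Kivinen, \emph{Unramified affine Springer fibers and isospectral Hilbert schemes}, Selecta Math. 26 (2020).
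\bibitem[Li]{Li} P. Li, \emph{Derived categories of character sheaves}, arXiv:1803.04289.
\bibitem[LY]{LY} G. Lusztig and Z. Yun, \emph{Endoscopy for Hecke categories, character sheaves and representations}, Forum Math. Pi 8 (2020).
\bibitem[MV]{MV} I. Mirkovi\'c and K. Vilonen, \emph{Characteristic varieties of character sheaves}, Invent. Math. 93 (1988).
\bibitem[OR]{OR} A. Oblomkov and L. Rozansky, \emph{Knot homology and sheaves on the Hilbert scheme of points on the plane}, Selecta Math. 24 (2018).
\bibitem[Tri]{Tri} M.-T. Trinh, \emph{From the Hecke category to the unipotent locus}, arXiv:2106.07444.
\end{thebibliography}
\end{document}
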